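\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\ddb}{i\partial\overline\partial}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}
\title[Positive line bundles on pseudoconcave manifolds]{Positive line bundles on pseudoconcave manifolds\\ and the failure of the Kodaira embedding theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact CR manifold with indefinite Levi form, the known methods produce CR sections of a positive line bundle only with the help of a transversal symmetry, or of a further condition on the curvature or the spectrum. We prove that some such help is necessary. Our first main result gives, for every Levi signature $(p,q)$ with $p,q\ge1$, a compact real-analytic CR manifold which carries a positive CR line bundle, although no CR line bundle on it has two independent CR sections. Thus the Kodaira embedding theorem and the Grauert--Riemenschneider criterion fail in every indefinite signature, and positivity is not the answer to a question of Henkin and Marinescu. The examples lie arbitrarily close to CR manifolds with a transversal $S^1$ action.

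Our second main result determines what positivity means on a strongly pseudoconcave domain. A line bundle on a compact complex manifold of dimension $N\ge2$ is positive outside a compact part of a Stein open set if and only if it has a metric whose curvature has $N-1$ positive eigenvalues everywhere. It then suffices to remove finitely many small disjoint balls. In particular, in every such dimension there are strongly pseudoconcave manifolds with a positive line bundle and no nonconstant meromorphic function.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the results}

\subsection{Introduction and motivation}

Let $X$ be a compact connected CR manifold of dimension $2n+1$. If its Levi form is definite and $n\ge2$, then CR functions embed $X$ in a complex Euclidean space, by the theorem of Boutet de Monvel \cite{BdM}. Suppose instead that $X$ is \emph{pseudoconcave}, which means that the Levi form has eigenvalues of both signs at each point. All CR functions are then constant. One turns to projective embeddings, and to the spaces $H^0_b(X,L^k)$ of CR sections of the powers of a CR line bundle $L$.

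Henkin and Marinescu asked when $\dim H^0_b(X,L^k)$ grows like $k^{n+1}$; see \cite[pp.~47--48]{Ma96} and \cite[Question 1.22]{CHT}. On a compact complex manifold, positivity of $L$ gives maximal growth and an embedding. Its CR counterpart is the following.

\begin{que}\label{q:CR}
\emph{Let $L$ be a positive CR line bundle over a compact pseudoconcave CR manifold $X$. Does $\dim H^0_b(X,L^k)$ grow like $k^{n+1}$? Does $X$ embed in a projective space? Is this so at least when the Levi form has many eigenvalues of each sign?}
\end{que}

Affirmative results are known under three kinds of additional hypothesis.

The first is a transversal CR vector field which preserves $L$ and its metric. In this setting the growth $k^{n+1}$ is obtained by Hsiao \cite{Hs15} and by Cheng, Hsiao and Tsai \cite[Corollary 1.26]{CHT}. An embedding theorem for $S^1$ actions is proved by Hsiao, Li and Marinescu \cite{HLM}. Recent work in higher codimension \cite{HY} also assumes a transversal action.

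The second comes from the Morse inequalities of Hsiao and Marinescu \cite{HM}, which need no symmetry. They involve the pencil $R^L+s\mathcal L$, $s\in\R$, spanned by the curvature and the Levi form. When $\mathcal L$ has two eigenvalues of each sign, they bound $\dim H^0_b(X,L^k)$ below by a difference of two integrals. One is taken over the positive definite members of the pencil, and the other over the members with one negative eigenvalue. Positivity of $L$ does not determine the sign of this difference, so a further condition on the eigenvalues is imposed.

The third is a spectral gap for the Kohn Laplacian, as in \cite{Hs18}.

The same difficulty arises on complex manifolds with a concave end, which are the subject of \cite{Ma96}; see also \cite[Section 3.4]{MM}. The most favourable case is that of a strongly pseudoconcave end.

\begin{que}\label{q:concave}
\emph{Let $U$ be a strongly pseudoconcave complex manifold of dimension $N\ge3$ with a positive line bundle. Does $U$ have $N$ algebraically independent meromorphic functions?}
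\end{que}

Dimension two is excluded because a concave end of a surface need not be fillable \cite{Ro,AS}. From dimension three on, Rossi's theorem \cite{Ro} fills every such end.

We answer both questions in the negative. In our examples there is not a single nonconstant meromorphic function.

\subsection{Main theorems}

The terminology is fixed in Section~\ref{s:prelim}. Our first main result concerns CR manifolds.

\begin{thm}\label{t:CR}
Let $p,q\ge1$ and $n=p+q$. There exist a compact connected real-analytic CR manifold $X$ of dimension $2n+1$, with Levi form of signature $(p,q)$ at every point, and a positive CR line bundle $L$ over $X$, with the following properties.
\begin{enumerate}
\item[i)] $H^0_b(X,L^k)=0$ for every integer $k\ne0$.
\item[ii)] $\dim H^0_b(X,F)\le1$ for every CR line bundle $F$ over $X$. In particular, every CR map from $X$ to a projective space is constant.
\item[iii)] $X$ is a real hypersurface of a complex torus. The bundle $L$ extends holomorphically to the torus and has positive curvature in a full neighbourhood of $X$.
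\end{enumerate}
Moreover, a sequence of such pairs converges in the $C^\infty$ topology to a pair $(X_0,L_0)$ of the same signature, where $X_0$ has a free transversal CR $S^1$ action, $L_0$ is rigid and positive, and $\dim H^0_b(X_0,L_0^k)\ge ck^{n+1}$ for some $c>0$ and all large $k$.
\end{thm}

The last assertion shows that the symmetry in \cite{CHT,HLM} cannot be replaced by approximate symmetry. No $C^\infty$-open condition which holds for all these symmetric pairs can guarantee even one nonzero CR section of a positive power of $L$.

Our second main result identifies the line bundles which become positive when a Stein piece is removed from a compact manifold. A \emph{coordinate ball} is a closed Euclidean ball contained in some holomorphic chart.

\begin{thm}\label{t:balls}
Let $M$ be a compact connected complex manifold of dimension $N\ge2$, and let $\theta$ be a smooth closed real $(1,1)$-form on $M$. The following are equivalent.
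\begin{enumerate}
\item[a)] For some $\psi\in C^\infty(M,\R)$, the form $\theta+\ddb\psi$ has at least $N-1$ positive eigenvalues at every point.
\item[b)] For some $\psi\in C^\infty(M,\R)$, the form $\theta+\ddb\psi$ is positive definite outside the interiors of finitely many pairwise disjoint coordinate balls.
\item[c)] For some $\psi\in C^\infty(M,\R)$, the form $\theta+\ddb\psi$ is positive definite outside a compact set which has a Stein open neighbourhood.
\end{enumerate}
When these conditions hold, the balls in \textup{b)} can be chosen with arbitrarily small diameters and arbitrarily small total volume.
\end{thm}

Condition a) is the partial positivity of Andreotti and Grauert \cite{AG}. The substance of the theorem is the implication a)$\Rightarrow$b). The balls cannot be reduced to points, since a compact manifold which is K\"ahler off a finite set is K\"ahler \cite{Mi}.

\subsection{Applications}

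Theorem~\ref{t:CR} settles the Kodaira problem for all nondegenerate signatures in dimension at least five.

\begin{cor}\label{c:sign}
Let $p,q\ge0$ and $p+q\ge2$. The assertion that every compact Levi-nondegenerate CR manifold of signature $(p,q)$ with a positive CR line bundle embeds in a projective space is true if and only if $pq=0$.
\end{cor}

Theorem~\ref{t:balls} answers Question~\ref{q:concave}.

\begin{cor}\label{c:concave}
For every $N\ge2$ there is a connected strongly pseudoconcave manifold $U$ of dimension $N$, with a positive line bundle $L$, such that all meromorphic functions on $U$ are constant and $H^0(U,L^k)=0$ for $k\ne0$. One can take for $U$ the complement of finitely many disjoint coordinate balls in a complex torus.
\end{cor}

It also shows what remains of the Kodaira vanishing theorem, and gives a topological criterion for the existence of sections.

\begin{cor}\label{c:RR}
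Let $M$ be as in Theorem~\ref{t:balls}. Let $L$ be a Hermitian holomorphic line bundle on $M$, with positive curvature outside a compact subset of a Stein open set. Then for large $k$
\begin{equation}\label{e:RR}
\dim H^0(M,L^k)-\dim H^1(M,L^k)=\int_M\mathrm{Td}(M)\,\mathrm{ch}(L^k).
\end{equation}
In particular $L$ is big if $\int_Mc_1(L)^N>0$. This strict inequality cannot be replaced by $\ge$.
\end{cor}

\begin{cor}\label{c:surf}
Every compact complex surface has a K\"ahler metric on the complement of finitely many disjoint coordinate balls.
\end{cor}

\begin{rem}
We do not characterize the abstract pairs $(X,L)$ for which the growth is maximal. Also, Theorem~\ref{t:balls} treats only the strongest form of concavity, and assumes a smooth compactification.
\end{rem}

\subsection{Examples}\label{s:ex}

Let $M=(\C^N\setminus\{0\})/2^{\mathbb Z}$ be a Hopf manifold, and let $L$ be the pull-back of $\mathcal O(1)$ from $\PP^{N-1}$. Its curvature is semipositive of rank $N-1$. By Theorem~\ref{t:balls}, $L$ is positive outside finitely many balls, although $M$ is not K\"ahler. Here $c_1(L)^N=0$ and $\dim H^0(M,L^k)=\binom{N-1+k}{k}$, so $L$ is not big.

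A positive CR line bundle can also fail to have sections when $X$ itself is projective and homogeneous.

\begin{prop}\label{p:hom}
Let $m\ge2$ and
\[
X=\bigl\{([z],[w])\in\PP^m\times\PP^m;\ 2|\langle z,w\rangle|^2=|z|^2|w|^2\bigr\}.
\]
Then $X$ is homogeneous under $SU(m+1)$ and has Levi signature $(m-1,m)$. For each $a\in\,]0,1[$ there is a positive CR line bundle $L_a$ on $X$ whose sections are homogeneous of bidegree $(a,1-a)$. If $a$ is irrational, then $H^0_b(X,L_a^k)=0$ for all $k\ge1$.
\end{prop}

\subsection{The idea of the proofs, and related work}

A line bundle of indefinite curvature on an abelian variety can be ample on a complete intersection $Y$. That the ample cone may grow under restriction is known; see Hassett, Lin and Wang \cite{HLW}. Such a bundle is positive along the boundary $X$ of a thin tube about $Y$, and $X$ is pseudoconcave if $Y$ has positive dimension and codimension at least two. We then deform the torus so that the bundle survives and all divisors disappear. The signature of $X$ and the positivity along $X$ persist, because they are open conditions. Finally, meromorphic sections near $X$ extend to the whole torus, where there are only trivial ones. The extension argument uses the boundary distance, in the manner of Hirschowitz \cite{Hi}.

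For Theorem~\ref{t:balls}, we correct the one bad eigenvalue by functions which are subharmonic in the bad direction and vary slowly in the others. A compactly supported function cannot be subharmonic unless it vanishes, but the defect can be confined to a thin lens. Nearby lenses are almost parallel, so they can be made disjoint. The converse c)$\Rightarrow$a) is a standard cut-off argument. It is the analytic counterpart of K\"uronya's result \cite{Ku} that ampleness on an ample divisor forces asymptotic vanishing of cohomology above degree one.

The closest earlier construction known to us is that of Falla Luza, Loray and Pereira \cite{FLP}. Using local leaf spaces of foliations, they obtain germs without nonconstant meromorphic functions along projective submanifolds with ample normal bundle, when the codimension is at least the dimension. Tubes in their germs may well give further examples with property ii) of Theorem~\ref{t:CR}. Our construction takes place inside a compact K\"ahler manifold and allows tubes of small codimension. We do not use the results of \cite{FLP} or \cite{CHT} in the proofs.

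Part I collects the tools. Part II proves the results stated above.

\bigskip
\begin{center}\large Part I: Preparatory foundations\end{center}

\section{Preliminaries}\label{s:prelim}

\subsection{Set up and terminology}

We identify real $(1,1)$-forms with Hermitian forms, so that $i\,dz\wedge d\bar z$ corresponds to $|dz|^2$. The curvature of a Hermitian holomorphic line bundle is the real $(1,1)$-form representing $2\pi c_1$. Multiplying the metric by $e^{-\psi}$ adds $\ddb\psi$ to the curvature.

A CR manifold $X$ is smooth, of dimension $2n+1$, and $T^{1,0}X$ has rank $n$. We assume that there is a nowhere vanishing real $1$-form $\omega_0$ which annihilates $T^{1,0}X\oplus T^{0,1}X$. The Levi form is $\mathcal L(Z,\overline W)=i\omega_0([Z,\overline W])$. Changing the sign of $\omega_0$ interchanges the two entries of its signature.

A CR line bundle $L$ is a line bundle with smooth CR transition functions, and $H^0_b(X,L)$ is the space of its smooth CR sections. Given a Hermitian metric on $L$, consider the unitary connections whose restriction to $T^{0,1}X$ is $\overline\partial_b$. Any two differ by an imaginary multiple of $\omega_0$. Their curvatures therefore give Hermitian forms on $T^{1,0}X$ which differ by real multiples of $\mathcal L$. We call $L$ \emph{positive} if one of these forms is positive definite everywhere, for some metric. If $X$ is a hypersurface of a complex manifold, a holomorphic line bundle with positive curvature along $X$ restricts to a positive CR line bundle.

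Suppose that $X$ has a free transversal CR $S^1$ action. The pull-back of a positive line bundle from the complex manifold $X/S^1$ is then rigid and positive in the sense of \cite{CHT}. This is the only case of rigidity that we need.

\subsection{Classical results}

We use the following facts.

\begin{enumerate}
\item[(F1)] (Lewy; see \cite[Chapter 14]{Bo}.) Let $X$ be a smooth real hypersurface of a complex manifold. If its Levi form at $x$ has eigenvalues of both signs, then every germ of a smooth CR function at $x$ is the restriction of a unique holomorphic germ.
\item[(F2)] (Levi, Oka; see \cite[Chapters 2 and 3]{JP}.) Let $f$ be meromorphic on a connected open set $D\subset\C^N$. For $x\in D$, let $d(x)$ be the supremum of the radii of the Euclidean balls centred at $x$ to which the germ $f_x$ extends meromorphically. Then either $d\equiv\infty$, or $-\log d$ is continuous and plurisubharmonic on $D$. This expresses the pseudoconvexity of the Riemann domain of existence of $f$.
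\item[(F3)] (Hartogs, Levi.) If $N\ge2$, a meromorphic function on a spherical shell in $\C^N$ extends meromorphically to the enclosed ball.
\item[(F4)] (Andreotti and Grauert \cite{AG}.) Let $M$ be a compact complex manifold of dimension $N$. If the curvature of $L$ has at least $N-1$ positive eigenvalues everywhere, then $H^j(M,L^k)=0$ for $j\ge2$ and large $k$.
\end{enumerate}

\subsection{Tori without hypersurfaces}

The next lemma is a standard genericity statement. We include its proof.

\begin{lem}\label{l:torus}
Let $T_0=(V/\Lambda,J_0)$ be a complex torus. Let $L$ be a Hermitian holomorphic line bundle on $T_0$ whose curvature $\omega$ is translation invariant, nondegenerate and indefinite. There are linear complex structures $J$ on $V$, arbitrarily close to $J_0$, such that:
\begin{enumerate}
\item[i)] $\omega$ has type $(1,1)$ for $J$ and keeps its signature. Hence the Chern connection of $L$ defines a holomorphic line bundle $L_J$ on $T_J=(V/\Lambda,J)$ with curvature $\omega$.
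\item[ii)] All meromorphic functions on $T_J$ are constant, and $L_J^k$ has no nonzero meromorphic section for $k\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $G=Sp(V,\omega)$. Every $J=gJ_0g^{-1}$ with $g\in G$ satisfies i).

Let $\alpha\notin\R\omega$ be an alternating form on $V$ which is integral on $\Lambda$. The set $G_\alpha$ of those $g$ for which $gJ_0g^{-1}$ preserves $\alpha$ is a closed real-analytic subset of the connected group $G$. Suppose that $G_\alpha=G$. Then the stabilizer of $\alpha$ contains the normal subgroup generated by the noncentral element $J_0$, and this subgroup is $G$. But the only $G$-invariant alternating forms are the multiples of $\omega$. Hence $G_\alpha$ is nowhere dense. By Baire's theorem we can choose $g$ near the identity and outside all the sets $G_\alpha$. Every integral $(1,1)$-class of $T_J$ then lies in $\R\omega$.

Averaging the current of integration of a complex hypersurface over translations gives a nonzero semipositive invariant form with integral class. Since $\omega$ is indefinite, $T_J$ contains no complex hypersurface. So a nonzero meromorphic section of a line bundle has neither zeros nor poles, and trivializes the bundle. As $c_1(L_J^k)\ne0$ for $k\ne0$, this proves ii).
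\end{proof}

\section{Extension from pseudoconcave hypersurfaces of a torus}

\begin{lem}\label{l:max}
Let $X$ be a smooth real hypersurface through $x_0\in\C^N$, whose Levi form at $x_0$ has eigenvalues of both signs. Let $u$ be continuous and plurisubharmonic near $x_0$. If $u\le u(x_0)$ on $X$, then $u\le u(x_0)$ on a neighbourhood of $x_0$ in $\C^N$.
\end{lem}

\begin{proof}
Diagonalize the Levi form and remove the holomorphic quadratic terms of a defining function $\rho$. This gives holomorphic coordinates centred at $x_0$ in which
\[
\rho(\zeta e_1)=|\zeta|^2+O(|\zeta|^3),\qquad \rho(\zeta e_2)=-|\zeta|^2+O(|\zeta|^3).
\]
Fix a small $\varepsilon>0$. For all $a$ close enough to $0$ and all $|\zeta|=\varepsilon$, we have $\rho(a+\zeta e_1)>0$ and $\rho(a+\zeta e_2)<0$.

If $\rho(a)<0$, consider the component of $\{|\zeta|<\varepsilon;\ \rho(a+\zeta e_1)<0\}$ which contains $0$. Its boundary is mapped into $X$ by $\zeta\mapsto a+\zeta e_1$. The maximum principle gives $u(a)\le u(x_0)$. If $\rho(a)>0$, argue in the same way with $e_2$ and $-\rho$.
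\end{proof}

\begin{prop}\label{p:ext}
Let $T=\C^N/\Lambda$ be a complex torus and let $X\subset T$ be a compact connected pseudoconcave real hypersurface. Assume that $\pi_1(X)\to\Lambda$ is surjective. Let $F$ be a holomorphic line bundle on $T$. Then every meromorphic section of $F$ defined near $X$ agrees near $X$ with a meromorphic section of $F$ on $T$.
\end{prop}

\begin{proof}
The inverse image $\widetilde X\subset\C^N$ of $X$ is connected, by the assumption on $\pi_1$. The pull-back of $F$ to $\C^N$ is trivial. So the section becomes a meromorphic function $f$ on a connected $\Lambda$-invariant neighbourhood of $\widetilde X$, with
\begin{equation}\label{e:aut}
f(x+\lambda)=e_\lambda(x)f(x),\qquad\lambda\in\Lambda,
\end{equation}
where the $e_\lambda$ are entire and have no zeros. Let $d$ be the function of (F2). By \eqref{e:aut} it is $\Lambda$-periodic.

Suppose that $d$ is finite. Then it attains its minimum $\delta>0$ on $\widetilde X$ at some point $x_0$. Lemma~\ref{l:max}, applied to $-\log d$, gives $d\ge\delta$ on a ball $B(x_0,\varepsilon)$ on which $f$ is defined, with $0<\varepsilon<\delta$.

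For $a\in B(x_0,\varepsilon)$, the germ $f_a$ extends to $B(a,\delta)$. The extension equals $f$ on the convex set $B(a,\delta)\cap B(x_0,\varepsilon)$, which contains both $a$ and $x_0$. Any two of these extensions therefore agree near $x_0$, and hence on the convex intersection of their domains. Together they extend $f_{x_0}$ to $B(x_0,\delta+\varepsilon)$. This contradicts $d(x_0)=\delta$.

Thus $d\equiv\infty$, and a germ of $f$ extends meromorphically to $\C^N$. By the identity theorem the extension equals $f$ near $\widetilde X$ and satisfies \eqref{e:aut} everywhere.
\end{proof}

\begin{cor}\label{c:ext}
Let $X\subset T$ be as in Proposition~\ref{p:ext}.
\begin{enumerate}
\item[i)] If a holomorphic line bundle $F$ on $T$ has no nonzero meromorphic section, then $H^0_b(X,F)=0$.
\item[ii)] If all meromorphic functions on $T$ are constant, then $\dim H^0_b(X,F)\le1$ for every CR line bundle $F$ on $X$, whether or not it extends to $T$.
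\end{enumerate}
\end{cor}

\begin{proof}
By (F1), a CR section of a holomorphic line bundle extends holomorphically to a neighbourhood of $X$. So i) follows from Proposition~\ref{p:ext}.

For ii), let $\sigma_0,\sigma_1$ be CR sections with $\sigma_0\ne0$. In local CR frames they extend to holomorphic germs by (F1), and so do the transition functions. The set of points of $X$ at which the germ extending $\sigma_0$ is zero is open and closed, hence empty. The quotients $\sigma_1/\sigma_0$ are therefore meromorphic germs, and they do not depend on the frame. They define a meromorphic function near $X$. By Proposition~\ref{p:ext} it extends to $T$, so it is constant.
\end{proof}

\section{Gaining one positive direction outside disjoint balls}

\begin{prop}\label{p:perf}
Let $(M,g)$ be a compact Hermitian manifold of dimension $N\ge2$. Let $K\subset M$ be compact, and let $\ell\subset T^{1,0}M|_K$ be a continuous field of complex lines. Define the Hermitian form $\nu$ by $\nu(Z)=|\mathrm{pr}_\ell Z|^2$ over $K$, where $\mathrm{pr}_\ell$ is the orthogonal projection, and by $\nu=0$ elsewhere.

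For every $\varepsilon>0$ there exist $\psi\in C^\infty(M,\R)$ and finitely many pairwise disjoint coordinate balls, with diameters and total volume less than $\varepsilon$, such that
\[
\ddb\psi\ge\nu-\varepsilon g
\]
outside the interiors of the balls.
\end{prop}

\begin{proof}
We use three parameters $\sigma$, $R$, $\delta$. They are chosen in this order, with $\sigma$ small, $R\ge1$ large and $\delta$ small. The symbol $o(1)$ denotes a quantity which tends to zero uniformly as $\delta\to0$, for fixed $\sigma$ and $R$.

\emph{Step 1: rescaled coordinates.} Fix a finite atlas of $M$. For each $x\in K$, an affine change of one of its charts gives holomorphic coordinates $z^x=(z',z_N)$ centred at $x$, with $g_x=\sum|dz_j|^2$ and $\ell_x=\C\,\partial/\partial z_N$. We can take them to be defined on a ball of fixed radius, with transition maps uniformly bounded in $C^2$. Put
\[
w^x=(w',w_N)=\Bigl(\frac{z'}{R\delta},\frac{z_N}{\delta}\Bigr),\qquad D_x(\varrho)=\{|w^x|<\varrho\}.
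\]
If $D_x(20)$ meets $D_y(20)$, then
\begin{equation}\label{e:trans}
w^y=\Phi\circ w^x+o(1)\quad\text{on }D_x(20)\cup D_y(20),
\end{equation}
where $\Phi$ is an affine isometry with linear part in $U(N-1)\times U(1)$. Indeed, these sets lie within distance $O(R\delta)$ of $x$. By the uniform continuity of $g$ and $\ell$, the differential of $z^y\circ(z^x)^{-1}$ there differs by $o(1)$ from a fixed element of $U(N-1)\times U(1)$. The rescaling commutes with this element and multiplies the error by at most $R$.

\emph{Step 2: a covering.} Choose points $x_1,x_2,\dots\in K$ successively, with $x_j\notin D_{x_i}(1)$ for all $i<j$. By compactness the process stops, and the sets $D_{x_i}(1)$ then cover $K$.

Call $j$ a neighbour of $i$ if $D_{x_j}(5)$ meets $D_{x_i}(5)$. By \eqref{e:trans}, for small $\delta$ the points $w^{x_i}(x_j)$ given by the neighbours of $i$ lie in the ball of radius $11$ and have mutual distances at least $1/2$. Hence each $i$ has at most $m$ neighbours, itself included, where $m$ depends only on $N$.

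\emph{Step 3: the balls.} Assume $36m\sigma^2<1$. In the coordinates $w=w^{x_i}$ put
\[
B_i=\Bigl\{\frac{|w'|^2}{16}+\frac{|w_N-a_i|^2}{\sigma^2}\le1\Bigr\}\subset D_{x_i}(5),
\]
where $a_i\in\C$, $|a_i|\le1/2$, is to be chosen. After an affine change of coordinates $B_i$ is a Euclidean ball.

We choose the $a_i$ inductively. A ball $B_j$ with $j<i$ can meet $B_i$ only if $j$ is a neighbour of $i$. By \eqref{e:trans}, for small $\delta$ such a $B_j$ lies in a set $\{|w_N-b_j|\le2\sigma\}$ in the coordinates $w^{x_i}$. The discs $\{|\zeta-b_j|\le3\sigma\}$ have total area at most $9\pi m\sigma^2<\pi/4$. We can thus choose $a_i$ outside all of them, and then $B_i$ is disjoint from the earlier balls.

We have $\mathrm{vol}\,B_i\le C_N\sigma^2\,\mathrm{vol}\,D_{x_i}(1)$, and no point lies in more than $m$ of the sets $D_{x_i}(1)$. So the total volume is at most $C_Nm\sigma^2\,\mathrm{vol}\,M$. Fix $\sigma$ so that this is less than $\varepsilon$. The diameters are $O(R\delta)$.

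\emph{Step 4: the function.} Choose a real radial function $G\in C_0^\infty(\{|\zeta|<3\})$ such that
\[
G_{\zeta\bar\zeta}\ge0\ \text{ for }|\zeta|\ge\sigma/2,\qquad G_{\zeta\bar\zeta}\ge1\ \text{ for }\sigma/2\le|\zeta|\le2.
\]
To obtain $G$, prescribe $G_{\zeta\bar\zeta}$ as a smooth radial function with compact support in $\{|\zeta|<3\}$ and with these two properties. Adjust it on $\{|\zeta|<\sigma/2\}$ so that its integral is zero. Its logarithmic potential then vanishes outside a disc of radius less than $3$.

Choose also $\chi\in C_0^\infty(\{|w'|<2\})$ with $\chi\ge0$ and $\chi=1$ on $\{|w'|\le1\}$. Put
\[
\psi_i=\delta^2\chi(w')\,G(w_N-a_i),\qquad\psi=\sum_i\psi_i.
\]
The function $\psi_i$ is supported in $D_{x_i}(5)$. In the coordinates $z=z^{x_i}$,
\begin{equation}\label{e:hess}
\ddb\psi_i=\chi(w')\,G_{\zeta\bar\zeta}(w_N-a_i)\,|dz_N|^2+E_i,\qquad -\frac CRg\le E_i\le\frac CRg,
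\end{equation}
where $C$ depends only on $\chi$ and $G$. This holds because every other second derivative contains at least one derivative in $z'$, which contributes a factor $R^{-1}$.

The set $\{|w'|\le2,\ |w_N-a_i|\le\sigma/2\}$ lies in the interior of $B_i$. Outside this interior, the first term of \eqref{e:hess} is therefore nonnegative. On the part of $D_{x_i}(1)$ outside this interior it is at least $|dz_N|^2$. On $K\cap D_{x_i}(1)$ we have $|dz_N|^2\ge\nu-o(1)g$. Each point lies in at most $m$ of the supports, and each point of $K$ lies in some $D_{x_i}(1)$. Hence
\[
\ddb\psi\ge\nu-\bigl(mCR^{-1}+o(1)\bigr)g
\]
outside the interiors of the $B_i$. It remains to take $R$ large and then $\delta$ small.
\end{proof}

\bigskip
\begin{center}\large Part II: Proofs of main theorems\end{center}

\section{Proofs of Theorem~\ref{t:CR} and Corollary~\ref{c:sign}}

Put $N=n+1=p+q+1$ and $r=p+1$.

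\subsection{An indefinite bundle which is ample on a complete intersection}

Let $E$ be an elliptic curve with a line bundle $A_E$ of degree $N\ge3$. Let $B$ be an abelian variety of dimension $N-1$ with a very ample line bundle $A_B$. Then $A=A_E\boxtimes A_B$ is very ample on $T_0=E\times B$. Give $A_E$ and $A_B$ real-analytic metrics with translation invariant curvature, and let $\omega_A>0$ be the curvature of $A$.

Vanishing on a given fibre $E\times\{b\}$ imposes $N$ independent conditions on a section of $A$, whereas $\dim B=N-1$. So the zero set of a general section contains no fibre. By Bertini's theorem we can choose $s=(s_1,\dots,s_r)\in H^0(T_0,A)^{\oplus r}$, transverse to the zero section, such that $Y=\{s=0\}$ contains no fibre. Then $Y$ is smooth of dimension $q\ge1$. By the Lefschetz hyperplane theorem, $Y$ is connected and
\begin{equation}\label{e:pi1}
\pi_1(Y)\to\pi_1(T_0)\ \text{ is surjective.}
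\end{equation}

The projection $Y\to B$ is finite, so the pull-back of $A_B$ to $Y$ is ample. Put
\[
L=A_E^{-1}\boxtimes A_B^{\,l},
\]
with $l$ so large that $(L\otimes A^{-1})|_Y$ is ample. The curvature $\omega$ of $L$ is translation invariant, of signature $(N-1,1)$. Choose a metric of positive curvature on $(L\otimes A^{-1})|_Y$, and extend its weight smoothly to $T_0$. This gives $\psi_0\in C^\infty(T_0,\R)$ such that $\theta=\omega+\ddb\psi_0$ satisfies
\begin{equation}\label{e:theta}
(\theta-\omega_A)|_Y>0.
\end{equation}

\subsection{The symmetric model}

Write $(x,v)$ for a point of the total space of $A^{\oplus r}$ over $T_0$. For real $t$ put
\[
Z_t=\{(x,v);\ s(x)=tv\},\qquad X_t=\{(x,v)\in Z_t;\ |v|=1\}.
\]
Let $\Theta=\theta+\ddb|v|^2$. It is the curvature of a metric on the pull-back of $L$ to the total space.

The manifold $Z_0$ is the total space of $A^{\oplus r}|_Y$, and $X_0$ is its unit sphere bundle. At a point $(x,v)\in X_0$, use a holomorphic frame of $A$ whose norm equals $1$ to first order at $x$. In the resulting fibre coordinates,
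\begin{equation}\label{e:levi}
\ddb|v|^2=\sum_{j=1}^r|dv_j|^2-\omega_A
\end{equation}
at that point. The space $T^{1,0}X_0$ there is the sum of $T^{1,0}_xY$ and the hyperplane $v^\perp$ of the fibre. By \eqref{e:levi}, the Levi form of $X_0$ has signature $(r-1,q)=(p,q)$. By \eqref{e:theta} and \eqref{e:levi}, the form $\Theta|_{Z_0}$ is positive definite at the points of $X_0$.

The action $v\mapsto e^{i\vartheta}v$ on $X_0$ is free, CR and transversal, with quotient $Y\times\PP^{r-1}$. The tautological bundle $A\boxtimes\mathcal O(-1)$ becomes CR trivial on $X_0$, with $v$ as a frame. Hence the pull-back $L_0$ of $L$ to $X_0$ is also the pull-back of the ample bundle $(L\otimes A^{-1})\boxtimes\mathcal O(1)$. So $L_0$ is rigid and positive.

For $|\alpha|\le k$ and $\sigma\in H^0(Y,L^k\otimes A^{-|\alpha|})$, the product $\sigma v^\alpha$ is a CR section of $L_0^k$. The sum of these spaces over $\alpha$ is direct. Since $A|_Y$ has a nonzero section, each of them has dimension at least $\dim H^0(Y,(L\otimes A^{-1})^k)$, which grows like $k^q$. There are at least $k^r/r!$ multi-indices $\alpha$. Therefore $\dim H^0_b(X_0,L_0^k)\ge ck^{q+r}=ck^{n+1}$ for large $k$.

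\subsection{The two deformations}

The section $s$ is transverse to zero. Hence $X_0$ is a regular level set of $(s,|v|^2)$, and for small $t$ the $X_t$ form a smooth family of compact manifolds. Each $X_t$ is a real hypersurface of the complex manifold $Z_t$, and $Z_t$ varies smoothly near $X_0$. After trivializing the family, the CR structures of $X_t$ and of the pull-back of $L$ converge in $C^\infty$ to those of $(X_0,L_0)$ as $t\to0$. For small $t$, the Levi form of $X_t$ thus has signature $(p,q)$, and $\Theta|_{Z_t}$ is positive definite at the points of $X_t$.

Fix a small $t>0$. The projection identifies $Z_t$ with $T_0$, and $X_t$ with the connected real-analytic hypersurface $\{|s|=t\}$. The positivity of $\Theta$ becomes
\begin{equation}\label{e:pos}
\omega+\ddb\Psi>0\ \text{ at the points of }X_t,\qquad\Psi=\psi_0+t^{-2}|s|^2.
\end{equation}
The inclusion $X_t\to T_0$ is homotopic to the composite $X_0\to Y\to T_0$. The fibres of $X_0\to Y$ are connected, so $\pi_1(X_t)\to\pi_1(T_0)$ is surjective by \eqref{e:pi1}.

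Now keep the real torus, the real hypersurface $X_t$ and the function $\Psi$ fixed. Replace the complex structure $J_0$ of $T_0$ by a structure $J$ given by Lemma~\ref{l:torus}. Let $X$ be $X_t$ with the CR structure induced from $T_J$, and take for the line bundle of the theorem the restriction of $L_J$.

If $J$ is close enough to $J_0$, the Levi form of $X$ still has signature $(p,q)$, and \eqref{e:pos} still holds with the operators $\partial,\overline\partial$ of $J$. The left side of \eqref{e:pos} is the curvature of a metric on $L_J$. This proves iii) and the positivity of $L_J|_X$. Properties i) and ii) follow from Lemma~\ref{l:torus} and Corollary~\ref{c:ext}. For the assertion on CR maps, apply the bound in ii) to the pull-back of $\mathcal O(1)$.

Finally, take $t_j\to0$. For each $j$ choose $J_j$ so close to $J_0$ that the resulting pair is within $1/j$, in the $C^j$ norm, of the pair given by $t_j$ and $J_0$. These pairs converge to $(X_0,L_0)$. Theorem~\ref{t:CR} is proved. \qed

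\begin{proof}[Proof of Corollary~\ref{c:sign}]
If $pq=0$, the manifold is strongly pseudoconvex of dimension at least five. It embeds in a complex Euclidean space by \cite{BdM}, and hence in a projective space. If $pq\ne0$, Theorem~\ref{t:CR} gives a counterexample.
\end{proof}

\section{Proofs of Theorem~\ref{t:balls} and its corollaries}

\begin{proof}[Proof of Theorem~\ref{t:balls}]
a)$\Rightarrow$b). We may assume that $\theta$ itself has $N-1$ positive eigenvalues everywhere. Fix a Hermitian metric $g$, and let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $\theta$. Choose $0<c<\min_M\lambda_2$ and put $K=\{\lambda_1\le c\}$.

On $K$ the eigenvalue $\lambda_1$ is simple, so its eigenline $\ell$ is continuous. Define $\nu$ as in Proposition~\ref{p:perf}. For a large constant $C>0$ we have $\theta+C\nu\ge cg$ on all of $M$. Apply Proposition~\ref{p:perf} with any $\varepsilon<c/C$. Outside the interiors of the balls,
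\[
\theta+C\,\ddb\psi\ge(c-C\varepsilon)g>0.
\]
This proves b), together with the assertion on diameters and volume.

b)$\Rightarrow$c). A disjoint union of slightly larger open balls is Stein.

c)$\Rightarrow$a). We may assume that $\theta>0$ outside a compact subset $K$ of a Stein open set $W$. Let $\rho$ be a smooth strictly plurisubharmonic exhaustion of $W$ with $K\subset\{\rho<0\}$. Let $\kappa$ be a smooth nondecreasing function with $\kappa'=1$ on $]-\infty,0]$ and $\kappa=0$ on $[1,\infty[$. Then $\kappa(\rho)$ extends by zero to a smooth function on $M$. On $W$,
\[
\theta+C\,\ddb\kappa(\rho)=\theta+C\kappa'(\rho)\,\ddb\rho+C\kappa''(\rho)\,|\partial\rho|^2.
\]
For large $C$ this form is positive definite on the compact set $\{\rho\le0\}$. On $\{\rho>0\}$ it is positive definite on $\ker\partial\rho$, which has dimension at least $N-1$. Outside $W$ it equals $\theta>0$.
\end{proof}

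\begin{proof}[Proof of Corollary~\ref{c:concave}]
A product of $N$ elliptic curves carries a line bundle with invariant curvature of signature $(N-1,1)$. Lemma~\ref{l:torus} deforms it to a pair $(T_J,L_J)$. By Theorem~\ref{t:balls}, $L_J$ is positive on the complement $U$ of finitely many disjoint coordinate balls. This complement is connected and strongly pseudoconcave. By (F3), meromorphic functions on $U$ and sections of $L_J^k$ over $U$ extend meromorphically to $T_J$. Now apply part ii) of Lemma~\ref{l:torus}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:RR}]
By c)$\Rightarrow$a) and (F4), $H^j(M,L^k)=0$ for $j\ge2$ and large $k$. The Riemann--Roch theorem gives \eqref{e:RR}. Hence
\[
\dim H^0(M,L^k)\ge\frac{k^N}{N!}\int_Mc_1(L)^N-O(k^{N-1}).
\]
The Hopf manifold of Section~\ref{s:ex} shows that strict inequality is needed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:surf}]
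We may assume that the surface $M$ is not K\"ahler. By Lamari \cite{La}, it then carries a nonzero closed positive $(1,1)$-current. Let $\theta$ be a smooth form in the Bott--Chern class of this current, and let $g$ be a Gauduchon metric, so that $\partial\overline\partial g=0$. Then $\int_M\theta\wedge g>0$.

By \cite{Ga}, the equation $\ddb\psi\wedge g=f\,g^2$ is solvable whenever $\int_Mf\,g^2=0$. So we can arrange that $(\theta+\ddb\psi)\wedge g=c\,g^2$ for a constant $c>0$. A form with positive trace has a positive eigenvalue. Thus condition a) of Theorem~\ref{t:balls} holds with $N=2$, and b) gives the K\"ahler metric.
\end{proof}

\section{Proof of Proposition~\ref{p:hom}}

The group $SU(m+1)$ acts transitively on pairs of lines which make a given angle, so $X$ is homogeneous. It is a level set of
\[
\rho=\log|z\wedge w|^2-\log|z|^2-\log|w|^2.
\]
Take unit representatives $z,w$ of a point of $X$, and let $P$ be their span. The tangent space of $\PP^m\times\PP^m$ is the sum of the tangent space of $\PP(P)\times\PP(P)$ and of $\mathrm{Hom}(P,P^\perp)$. By invariance under $U(P^\perp)$, the two summands are orthogonal for $\ddb\rho$, and the second lies in $T^{1,0}X$.

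On the first summand $\ddb\rho$ is negative definite, and $T^{1,0}X$ meets this summand in a line. On the second it is the form
\[
\Xi\mapsto\mathrm{tr}(\Xi^*\Xi)-|\Xi z|^2-|\Xi w|^2.
\]
The operator $I-zz^*-ww^*$ on $P$ has eigenvalues $\pm|\langle z,w\rangle|$, so this form has signature $(m-1,m-1)$. Hence the Levi signature is $(m-1,m)$.

Let $\Gamma=\{(z,w);\ \mathrm{Re}\langle z,w\rangle>0\}$. It projects onto the neighbourhood $\{\langle z,w\rangle\ne0\}$ of $X$. Define a holomorphic line bundle $L_a$ on this neighbourhood as follows. Its local sections are the holomorphic functions $f$, on inverse images in $\Gamma$ of open sets, which satisfy
\[
f(\lambda z,\mu w)=\lambda\,(\mu/\lambda)^{1-a}f(z,w)
\]
whenever both points lie in $\Gamma$. We use the principal branch. The rule is consistent, because $\arg(\mu/\lambda)=\arg\langle z,w\rangle-\arg\langle\lambda z,\mu w\rangle$, and both arguments on the right lie in $]-\pi/2,\pi/2[$.

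The expression $|f|^2|z|^{-2a}|w|^{-2(1-a)}$ defines a metric on $L_a$. Its curvature is $a\omega_1+(1-a)\omega_2>0$, where $\omega_1,\omega_2$ are the Fubini--Study forms of the two factors. The group $SU(m+1)$ preserves $\Gamma$ and acts on $L_a$.

Suppose that $H^0_b(X,L_a^k)\ne0$. By the Peter--Weyl theorem it contains a nonzero finite-dimensional $SU(m+1)$-module $\mathcal V$. The action on $\mathcal V$ extends to $SL(m+1,\C)$. By (F1), the elements of $\mathcal V$ extend holomorphically near $X$, and the Lie algebra $\mathfrak{sl}(m+1,\C)$ acts on the extensions through its linear vector fields.

Choose $(z_0,w_0)\in\Gamma$ over $X$ at which some element of $\mathcal V$ is nonzero. Since $m\ge2$, there is a diagonalizable $\xi\in\mathfrak{sl}(m+1,\C)$ with integer eigenvalues such that $\xi z_0=z_0$ and $\xi w_0=0$. Every $f\in\mathcal V$ is homogeneous of degree $ka$ in $z$. So evaluation at $(z_0,w_0)$ is an eigenvector of $\xi$ on $\mathcal V^*$, with eigenvalue $ka$. Since $\exp(2\pi i\xi)=1$, this eigenvalue is an integer. For $k\ge1$ and irrational $a$ this is impossible. \qed

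\begin{thebibliography}{HLW}

\bibitem[AG]{AG} A. Andreotti and H. Grauert, \emph{Th\'eor\`emes de finitude pour la cohomologie des espaces complexes}, Bull. Soc. Math. France 90 (1962).

\bibitem[AS]{AS} A. Andreotti and Y.-T. Siu, \emph{Projective embedding of pseudoconcave spaces}, Ann. Scuola Norm. Sup. Pisa 24 (1970).

\bibitem[Bo]{Bo} A. Boggess, \emph{CR manifolds and the tangential Cauchy--Riemann complex}, CRC Press, 1991.

\bibitem[BdM]{BdM} L. Boutet de Monvel, \emph{Int\'egration des \'equations de Cauchy--Riemann induites formelles}, S\'eminaire Goulaouic--Lions--Schwartz 1974--1975.

\bibitem[CHT]{CHT} J.-H. Cheng, C.-Y. Hsiao and I-H. Tsai, \emph{Heat kernel asymptotics, local index theorem and trace integrals for CR manifolds with $S^1$ action}, arXiv:1511.00063.

\bibitem[FLP]{FLP} M. Falla Luza, F. Loray and J. V. Pereira, \emph{Submanifolds with ample normal bundle}, Bull. Lond. Math. Soc. (2024).

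\bibitem[Ga]{Ga} P. Gauduchon, \emph{La 1-forme de torsion d'une vari\'et\'e hermitienne compacte}, Math. Ann. 267 (1984).

\bibitem[HLW]{HLW} B. Hassett, H.-W. Lin and C.-L. Wang, \emph{The weak Lefschetz principle is false for ample cones}, Asian J. Math. 6 (2002).

\bibitem[Hi]{Hi} A. Hirschowitz, \emph{Pseudoconvexit\'e au-dessus d'espaces plus ou moins homog\`enes}, Invent. Math. 26 (1974).

\bibitem[Hs15]{Hs15} C.-Y. Hsiao, \emph{Existence of CR sections for high power of semi-positive generalized Sasakian CR line bundles over generalized Sasakian CR manifolds}, Ann. Global Anal. Geom. 47 (2015).

\bibitem[Hs18]{Hs18} C.-Y. Hsiao, \emph{Szeg\H{o} kernel asymptotics for high power of CR line bundles and Kodaira embedding theorems on CR manifolds}, Mem. Amer. Math. Soc. 254 (2018).

\bibitem[HLM]{HLM} C.-Y. Hsiao, X. Li and G. Marinescu, \emph{Equivariant Kodaira embedding for CR manifolds with circle action}, Michigan Math. J. 70 (2021).

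\bibitem[HM]{HM} C.-Y. Hsiao and G. Marinescu, \emph{Szeg\H{o} kernel asymptotics and Morse inequalities on CR manifolds}, Math. Z. 271 (2012).

\bibitem[HY]{HY} C.-Y. Hsiao and C. J. Yang, \emph{Semi-classical Szeg\H{o} kernel asymptotics on CR manifolds of high codimension}, arXiv:2610.25255.

\bibitem[JP]{JP} M. Jarnicki and P. Pflug, \emph{Extension of holomorphic functions}, de Gruyter, 2000.

\bibitem[Ku]{Ku} A. K\"uronya, \emph{Positivity on subvarieties and vanishing of higher cohomology}, Ann. Inst. Fourier 63 (2013).

\bibitem[La]{La} A. Lamari, \emph{Courants k\"ahl\'eriens et surfaces compactes}, Ann. Inst. Fourier 49 (1999).

\bibitem[MM]{MM} X. Ma and G. Marinescu, \emph{Holomorphic Morse inequalities and Bergman kernels}, Progr. Math. 254, Birkh\"auser, 2007.

\bibitem[Ma96]{Ma96} G. Marinescu, \emph{Asymptotic Morse inequalities for pseudoconcave manifolds}, Ann. Scuola Norm. Sup. Pisa 23 (1996).

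\bibitem[Mi]{Mi} Y. Miyaoka, \emph{Extension theorems for K\"ahler metrics}, Proc. Japan Acad. 50 (1974).

\bibitem[Ro]{Ro} H. Rossi, \emph{Attaching analytic spaces to an analytic space along a pseudoconcave boundary}, Proc. Conf. Complex Analysis (Minneapolis, 1964), Springer, 1965.

\end{thebibliography}
\end{document}
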